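# Dipole Unbinding and the Kosterlitz Flow in the Two-component Plasma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the canonical two-dimensional two-component Coulomb gas, with charges smeared at a scale $\lambda$ and paired into dipoles by the stable matching. We prove that, at fixed small $\lambda$ and in the thermodynamic limit, the dipoles undergo the unbinding transition predicted by Kosterlitz and Thouless. Their mean square length is infinite for $\beta\le 4+(b_*-o(1))\lambda$ and finite for $\beta\ge 4+(b_*+o(1))\lambda$, where $b_*$ is explicit. In the window $\beta=4+b\lambda$, the distribution of their lengths is asymptotically given by the solution of Kosterlitz's equations. We obtain the tail exponent $2+\lambda\sqrt{b^2-b_*^2}+o(\lambda)$ in the bound phase, and an exponentially large unbinding length with its exact rate in the other phase. The proof decomposes the particle configuration into neutral molecules and rests on a convexity estimate for the law of their signs.

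## 1. Introduction

### 1.1. Setting of the problem and objectives

We consider $N$ positive and $N$ negative unit charges in $[0,\sqrt N]^2$ at inverse temperature $\beta$. They interact through the logarithmic potential, regularized at a length $\lambda\in(0,1)$. Berezinskii [Be] and Kosterlitz and Thouless [KT] predicted a phase transition (the BKT transition) at a value of $\beta$ close to $4$ when $\lambda$ is small. The mechanism proposed in [KT] is geometric. At low temperature the charges are bound in dipoles of finite mean square length, and the transition occurs when this quantity diverges.

Boursier and Serfaty [BS2] made the notion of dipole precise by pairing the charges through the stable matching. They obtained a free-energy expansion and large-deviation estimates for multipoles as $\lambda\to0$. At fixed $\lambda$ their errors are a positive fraction of $N$, so they do not control the tail of the dipole length. They also leave open the existence of an exponentially large crossover scale at $\beta=4$.

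In this paper, we prove that these dipoles unbind at fixed $\lambda$. We find the slope of the transition line, and we show that the renormalization-group equations of Kosterlitz [K] describe the actual dipoles, scale by scale. The main ingredients are:

- *A decomposition into neutral molecules.* Reversing all the charges of one molecule preserves the matching and the decomposition. Given the unsigned configuration, the signs form an Ising model with dipolar couplings.
- *Convexity.* This Ising model is not weakly coupled, because a long dipole polarizes a large cloud of short ones. We write it in terms of a real Gaussian field and show that integrating this field over nested domains restores uniform convexity.
- *Matching upper and lower bounds.* The convexity estimate identifies the response of the gas to an inserted dipole. It yields two integral inequalities for the density of dipoles, and both converge to Kosterlitz's equations.

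### 1.2. The renormalization-group picture

We recall the heuristic of [KT, K], with lengths in units of $\lambda$. Let $\mathsf M(R)$ be the sum per unit area of the squared lengths of the dipoles shorter than $R$. These dipoles act as a dielectric, which lowers the effective inverse temperature at scale $R$ from $\beta$ to $\beta-\pi\beta^2\mathsf M(R)$. One therefore expects

$$
\frac{d\mathsf M}{d\log R}\approx 2\pi\zeta\,R^{4-\beta}\exp\Big(\pi\beta^2\int_1^R\mathsf M(s)\frac{ds}{s}\Big),\tag{1.1}
$$

where $\zeta$, of order $\lambda^2$, is the activity of a dipole. For $\beta=4+b\lambda$ and $R=e^{t/\lambda}$, this becomes the system (2.1) below. We do not use this heuristic in the proofs.

### 1.3. Prior results

Fröhlich and Spencer [FS2] proved that the lattice gas has a phase without screening at low temperature. Marchetti and Klein [MK] and Dimock and Hurd [DH] reached every $\beta>4$ at small activity. Falco [F1, F2] constructed the critical line of the lattice gas at small activity and computed correlations on it. A recent preprint [O] treats the whole rough phase of the discrete Gaussian model. These works use the sine–Gordon or height representation, in the grand-canonical ensemble, and they do not address a pairing of the particles. In the particle picture, Fröhlich and Spencer [FS1] asked for a proof of the transition in terms of neutral multipoles. Alastuey and Cornu [AC] and Alastuey and Forrester [AF] tested the hypothesis of nested dipoles on low-density expansions. For the present model, dipole formation was proved in [BS1].

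Several ideas below come from earlier work. Hierarchies of well-separated neutral clusters go back to [FS2], and our removal procedure is close to that of Gács [G]. Writing an Ising model as a log-concave mixture is due to Bauerschmidt and Bodineau [BB], and our locality estimate is in the spirit of Naddaf and Spencer [NS]. Holroyd, Pemantle, Peres and Schramm [HPPS] showed by a local modification that the stable matching of planar Poisson processes has infinite second moment; see also [HS]. Proposition 7.3 adapts their argument.

## 2. Definitions, method of proof and main results

### 2.1. Model

We use the model of [BS2]. Let $\chi\ge0$ be bounded and radial, supported in the unit disk, with integral $1$. Set $\mathsf g=-\log|\cdot|$, $\chi_\lambda=\lambda^{-2}\chi(\cdot/\lambda)$ and $\mathsf g_\lambda=\mathsf g*\chi_\lambda*\chi_\lambda$. The positive charges $x_i$ and the negative charges $y_i$ lie in $[0,\sqrt N]^2$, and their density is proportional to $e^{-\beta\mathsf F_\lambda}$, where

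$$
\mathsf F_\lambda=\sum_{i<j}\big(\mathsf g_\lambda(x_i-x_j)+\mathsf g_\lambda(y_i-y_j)\big)-\sum_{i,j}\mathsf g_\lambda(x_i-y_j).
$$

For $\beta>2$, we set $\mathcal Z_\beta=\int_{\mathbb R^2}e^{\beta\mathsf g_1}$ and $\zeta=\lambda^2/\mathcal Z_\beta$.

### 2.2. Dipoles

The stable matching repeatedly pairs the two closest opposite charges that are not yet paired. The pairs are called dipoles. Let $\nu_N$ be the law of the length, divided by $\lambda$, of a uniformly chosen dipole. A *limit law* is a subsequential weak limit of $\nu_N$ on $[0,\infty]$ as $N\to\infty$, with $\beta$ and $\lambda$ fixed.

**Definition 2.1.** The dipoles are *bound* if $\sup_N\int r^p\,d\nu_N<\infty$ for some $p>2$. They are *unbound* if $\int r^2d\nu=\infty$ for every limit law $\nu$.

### 2.3. Statement of the main results

For $b\in\mathbb R$, let $(\mathsf x,\mathsf y)$ solve Kosterlitz's equations

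$$
\mathsf x'=-16\pi\mathsf y,\qquad \mathsf y'=-\mathsf x\mathsf y,\qquad \mathsf x(0)=b,\qquad \mathsf y(0)=2\pi/\mathcal Z_4,\tag{2.1}
$$

on the maximal interval $[0,T_b)$. Set

$$
\mathsf m(t)=\int_0^t\mathsf y=\frac{b-\mathsf x(t)}{16\pi},\qquad b_*=\frac{8\pi}{\sqrt{\mathcal Z_4}}.
$$

Then $\mathsf x^2-32\pi\mathsf y=b^2-b_*^2$. If $b\ge b_*$, we have $T_b=\infty$ and $\mathsf x$ decreases to $\sqrt{b^2-b_*^2}$. If $b<b_*$, we have $T_b<\infty$ and $\mathsf x(t)\to-\infty$ as $t\to T_b$.

**Theorem 1 (Unbinding transition).**

1. *If $0<\beta\le4$, the dipoles are unbound for every $\lambda\in(0,1)$.*
2. *Let $\eta>0$ and $B>4$, and let $\lambda$ be small enough depending on $\eta$, $B$ and $\chi$. The dipoles are unbound if $\beta\le4+(b_*-\eta)\lambda$, and bound if $4+(b_*+\eta)\lambda\le\beta\le B$.*
3. *Let $b>b_*$, $\eta>0$, $\beta=4+b\lambda$ and $\kappa=2+\lambda\sqrt{b^2-b_*^2}$, and let $\lambda$ be small enough depending on $b$, $\eta$ and $\chi$. There exists $C=C(\lambda)$ such that $\nu_N(r>R)\le CR^{-\kappa+\eta\lambda}$ for all $N$ and $R\ge1$. Every limit law satisfies $\nu(r>R)\ge R^{-\kappa-\eta\lambda}$ for all large $R$.*

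**Theorem 2 (Kosterlitz flow).** *Let $b\in\mathbb R$, $\beta=4+b\lambda$ and $0<t<T_b$. Then*

$$
\lim_{\lambda\to0}\ \limsup_{N\to\infty}\ \Big|\lambda\int_{r\le e^{t/\lambda}}r^2\,d\nu_N-\mathsf m(t)\Big|=0 .
$$

**Remark 2.2 (The unbinding length).** For $b<b_*$, Theorem 2 shows that the truncated second moment ceases to be $O(1/\lambda)$ at the length $\exp((T_b+o(1))/\lambda)$. For $|b|<b_*$,

$$
T_b=\frac{\pi+2\arctan\big(b/\sqrt{b_*^2-b^2}\big)}{\sqrt{b_*^2-b^2}} .
$$

As $b\uparrow b_*$, this is the essential singularity predicted in [K]. At $\beta=4$ it gives $T_0=\sqrt{\mathcal Z_4}/8$, which identifies the crossover scale left open in [BS2].

**Remark 2.3 (Scope).** We locate the transition up to $o(\lambda)$, and we do not show that it is a single point within this window. The results concern dipole lengths. We do not prove Debye screening in the unbound phase.

### 2.4. Plan of the paper and notation

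Section 3 contains the energy bounds, and Section 4 defines the molecules. Section 5 proves the convexity estimate. Sections 6 and 7 prove the upper and lower bounds corresponding to (1.1). A counting lemma is proved in Appendix A.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\mathbb R^2;\mathbb R^2)$. The norm on a set $\Omega$ is $\|\cdot\|_\Omega$, and $[v]_B$ is the mean of $v$ on $B$. A field is *harmonic* where it is both divergence-free and curl-free.

Constants may depend on $\chi$, on an upper bound for $\beta$, and on the parameters of Subsection 4.3. They never depend on $N$, and they depend on $\lambda$ only when we say so. The notation $o(\cdot)$ refers to $\lambda\to0$ and is uniform in $N$, while $o_N(1)$ refers to $N\to\infty$ with everything else fixed. From Section 4 on, $\lambda$ is small unless stated otherwise.

We use the following classical facts.

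- (T1) [BL] If $\Phi(s,\theta)$ is convex on $\mathbb R\times\mathbb R^d$, then $s\mapsto-\log\int e^{-\Phi}d\theta$ is convex (Prékopa). A probability density $e^{-\Phi}$ with $\nabla^2\Phi\ge\frac12$ satisfies $\operatorname{Var}f\le2\mathbb E|\nabla f|^2$.
- (T2) [St, Ch. II] If disks $B_m$ and numbers $a_m\ge0$ satisfy $\sum_{B_m\subset B}a_m\le a|B|$ for every disk $B$, then $\sum_m a_m[|v|]_{B_m}^2\le Ca\|v\|^2$ (Carleson).
- (T3) [St, Ch. V] The Riesz transforms are bounded on $L^2$ of a Muckenhoupt $A_2$ weight, with a norm that depends only on the $A_2$ constant.

## 3. Electric formulation and energy bounds

From now on we divide all lengths by $\lambda$. The cutoff becomes $1$, and the box $\Lambda$ has area $V=N/\lambda^2$.

A configuration $\omega$ is a finite set of dipoles $i=(x_i,y_i)$, of lengths $r_i=|x_i-y_i|$. When we measure distances, we identify $\omega$ with its $2|\omega|$ points. It is *stable* if $|x_i-y_{i'}|\ge\min(r_i,r_{i'})$ for all $i\ne i'$. Outside a null set, the stable matching is the only pairing with this property [BS2, Section 4.1]. Define

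$$
E_\omega=\sqrt{\tfrac{\beta}{2\pi}}\sum_{i\in\omega}\big(\nabla\mathsf g*\chi(\cdot-x_i)-\nabla\mathsf g*\chi(\cdot-y_i)\big),\qquad w(\omega)=e^{\beta\mathsf g_1(0)|\omega|-\frac12\|E_\omega\|^2}.
$$

Then

$$
w(\omega\cup A)=w(\omega)w(A)e^{-\langle E_\omega,E_A\rangle}.\tag{3.1}
$$

A single dipole has weight $e^{\beta\mathsf g_1(r)}$, which is bounded and equals $r^{-\beta}$ for $r\ge2$.

On configurations of $n$ dipoles, let $d\omega=\frac1{n!}\prod dx_i\,dy_i$. Let $Z_n$ be the integral of $w$ over stable configurations of $n$ dipoles in $\Lambda$, and let $\mathbb P_n$ be the corresponding probability measure. The dipoles of the gas have law $\mathbb P_N$. We will often use the identity

$$
\int\sum_{A\subset\omega}F(A,\omega\setminus A)\,d\omega=\iint F(A,\omega)\,dA\,d\omega.\tag{3.2}
$$

The first lemma is the Gaussian domination of Fröhlich and Park [FP].

**Lemma 3.1.** *For every $n$ and every $v\in L^2$, we have $\mathbb E_ne^{\langle E_\omega,v\rangle}\le e^{\|v\|^2/2}$.*

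*Proof.* Let $X$ be a white noise and $\varphi(x)=X(E_{(x,0)})$. If we forget the matching, the integral of $e^{-\frac12\|E_\omega-v\|^2}$ is a constant times $\mathbb E\big[e^{-iX(v)}\,|\int_\Lambda e^{i\varphi}|^{2n}\big]$. This is largest at $v=0$. ∎

The next lemma shows that the energy of a stable configuration is at least the sum of the energies of its dipoles, up to a constant per dipole.

**Lemma 3.2.** *To every stable $A$ one can associate a field $v_A$, equal to $E_A$ if $|A|=1$, such that:*

1. *$|v_A|\le C/\operatorname{dist}(\cdot,A)$;*
2. *for every bounded nondecreasing $f\ge0$,*
$$\int f(\operatorname{dist}(z,A))|v_A(z)|^2dz\le2\beta\sum_{i\in A}\int_1^{r_i\vee1}f(s)\frac{ds}s+C|A|\sup f;$$
3. *$\frac12\|E_A\|^2\ge\frac12\|E_A-v_A\|^2+\beta\sum_{i\in A}\log^+r_i-C|A|$.*

*Proof.* For $|A|=1$ this follows from the explicit form of $E_A$. Let $|A|\ge2$. For $k\ge0$, let $X_k^\pm$ be the sets of positive and negative charges of the dipoles of length at least $2^{k+3}$, and let $X_k$ be their union. By stability, $\operatorname{dist}(X_k^+,X_k^-)\ge2^{k+3}$. With $\varphi_k(s)=\log^+(2^{k+1}/(s\vee2^k))$, set

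$$
h_k=\varphi_k(\operatorname{dist}(\cdot,X_k^+))-\varphi_k(\operatorname{dist}(\cdot,X_k^-)),\qquad v_A=\sqrt{\tfrac\beta{2\pi}}\sum_k\nabla h_k .
$$

We have $|\nabla h_k|=1/\operatorname{dist}(\cdot,X_k)$ on $S_k=\{2^k<\operatorname{dist}(\cdot,X_k)<2^{k+1}\}$, and $\nabla h_k=0$ elsewhere. This gives (1).

In (2), the diagonal terms give the main term, since $\operatorname{dist}(\cdot,A)\le\operatorname{dist}(\cdot,X_k)$. If $z\in S_k\cap S_l$ with $k<l$, the point $p$ of $X_k$ closest to $z$ is not in $X_l$. The triple $(p,k,l)$ contributes at most $C2^{k-l}\sup f$. For fixed $p$, the sum over $k,l$ with $p\in X_k\setminus X_l$ is at most $C\sup f$.

Finally, $\langle E_A,v_A\rangle=\beta\sum_{k,i}(h_k*\chi(x_i)-h_k*\chi(y_i))$. The summand equals $2\log2$ if $r_i\ge2^{k+3}$, and it is at least $-r_i2^{-k}$ otherwise. Hence $\langle E_A,v_A\rangle\ge2\beta\sum\log^+r_i-C|A|$. Together with (2) for $f=1$, this gives (3). ∎

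## 4. Molecules

### 4.1. Construction

For integers $j\ge0$, set $\ell_j=2^j$ and $K_j=\lambda^{-1}(1+\lambda j)^2$. We use three further lengths,

$$
\varrho_j=K_j^{0.4}\ell_j,\qquad D_j=K_j^{0.45}\ell_j,\qquad D_j'=K_j^{0.98}\ell_j .
$$

Note that

$$
\sum_jK_j^{-s}\le C_s\lambda^{s-1}\quad\text{for }s>\tfrac12,\qquad K_j/K_{j'}\le(1+j-j')^2\quad\text{for }j'\le j.\tag{4.1}
$$

Let $\alpha=0.9$. Initially each dipole is a *cluster*, of *size* $s=r+2$. At each level $j=1,2,\dots$ we do the following.

1. Link two clusters if their distance is at most $D_j$. A cluster with no link and with size at most $\ell_j$ is a *candidate*.
2. If a candidate has at least $200$ other candidates within distance $D_j'$, link it to all of them.
3. Remove the candidates that have no link. They are the *molecules of level $j$*.
4. Merge each connected component of $k+1\ge2$ clusters into one cluster, whose size is given by $s^\alpha=\sum s_i^\alpha+kD^\alpha$. Here $D=D_j$ or $D=D_j'$, according to the type of the links.

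The procedure terminates, and the molecules partition $\omega$. Every cluster present at the beginning of level $j$ has size larger than $\ell_{j-1}$. The points of a cluster $A$ lie on a connected graph of total length at most $s(A)$, and

$$
\sum_{i\in A}(r_i+2)^\alpha\le s(A)^\alpha.\tag{4.2}
$$

For a molecule $m$, we write $c_m$ for the barycenter of its points, and $\ell_m,K_m,\varrho_m,D_m,D_m'$ for the parameters of its level. Its smeared charges lie in $B(c_m,\ell_m)$. We say that $m'$ *covers* $m$ if $m'$ has a higher level and

$$
|c_m-c_{m'}|\le10\varrho_{m'}+10\ell_m .
$$

A molecule that is not covered is *exposed*.

### 4.2. Geometric properties

**Lemma 4.1.**

1. *If $m\ne m'$ and the level of $m'$ is at least that of $m$, then $\operatorname{dist}(m,m')>D_m$. A disk of radius $\varrho$ contains at most $C(1+(\varrho/D_j')^2)$ centers of level $j$.*
2. *A union of molecules has the same history when the procedure is run on it alone. The same holds, up to level $k$, for a cluster present at the beginning of level $k$.*
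3. *Reversing all the charges of a molecule preserves stability and the decomposition.*
4. *The molecules $m$ of lower level than $m'$ with $|c_m-c_{m'}|\le30\varrho_{m'}$ satisfy*
$$\varrho_m\le C\lambda^{0.05}\varrho_{m'},\qquad \sum_m(\lambda K_m)^{0.1}\ell_m^2\le C\lambda^{0.9}\varrho_{m'}^2 .$$
5. *If $m_{i+1}$ covers $m_i$ for $0\le i<k$, then $|c_{m_0}-c_{m_k}|\le12\varrho_{m_k}$. The disks $B(c_m,\varrho_m)$ of the exposed molecules are disjoint.*

*Proof.* Item (1) holds because a molecule has no link when it is removed. For (2), linked clusters never separate, and in the second step a candidate is linked to all the candidates responsible for its links. For (3), the procedure ignores signs, and by (1) two dipoles of different molecules are farther apart than the length of the shorter one.

In (4), item (1) gives $D_m\le31\varrho_{m'}$, which implies the first bound. By (1) and (4.1), the sum is at most

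$$
C\sum_{j:\,D_j\le31\varrho_{m'}}(\lambda K_j)^{0.1}\big(K_j^{-0.9}D_j^2+K_j^{-1.96}\varrho_{m'}^2\big)\le C\lambda^{0.9}\varrho_{m'}^2 .
$$

Item (5) follows from (4), from (1) and from the definition of a cover. ∎

For each molecule $m$, we fix a chain of covers ending at an exposed molecule $m^*$, with $m^*=m$ if $m$ is exposed. By item (3), given the unsigned configuration, the signs $\sigma_m=\pm1$ of the molecules have a law proportional to $e^{-\frac12\|E_\omega\|^2}$.

### 4.3. A dominating profile

In Sections 6 and 7 we work along a sequence such that

$$
\lambda\to0,\qquad\beta\to\beta_0\ge4,\qquad\liminf\,(\beta-4)/\lambda\ge b .
$$

Fix $\eta>0$. Let $(\bar{\mathsf x},\bar{\mathsf y})$ solve $\bar{\mathsf x}'=-\pi\beta_0^2\bar{\mathsf y}$ and $\bar{\mathsf y}'=-\bar{\mathsf x}\bar{\mathsf y}$, starting from $(b-\eta,\ (1+\eta)2\pi/\mathcal Z_{\beta_0})$. We fix $T$ such that one of the following holds:

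- $T<\infty$ and the solution exists on $[0,T]$;
- $T=\infty$ and $\bar{\mathsf x}$ has a positive limit.

After time $T$, we keep $\bar{\mathsf x}$ constant and continue to solve the second equation. With $\bar{\mathsf m}(t)=\int_0^{t\wedge T}\bar{\mathsf y}$, which is bounded, we have

$$
\bar{\mathsf y}(t)=\bar{\mathsf y}(0)\exp\Big(-\int_0^t\big(b-\eta-\pi\beta_0^2\bar{\mathsf m}\big)\Big).\tag{4.3}
$$

Let $J$ be the largest integer with $\ell_J\le e^{T/\lambda}$, with $J=\infty$ if $T=\infty$. Set $Y_j=\lambda^2\bar{\mathsf y}(\lambda\log\ell_j)$. Then

$$
Y_{j+1}/Y_j=1+O(\lambda),\qquad Y_j\le CK_j^{-2}\quad\text{for }j\le J+1.\tag{4.4}
$$

With a constant $C_0$ to be fixed in Lemma 6.1, define

$$
\rho(r)=\frac{\lambda^2}{2\pi}\,\bar{\mathsf y}(\lambda\log r)\,r^{-4}\quad\text{for }r\ge2,\qquad\rho(r)=C_0\lambda^2\quad\text{for }r<2 .
$$

For a set $A$ of dipoles, let $\rho(A)=\rho(r)$ if $A$ is one dipole of length $r$, and $\rho(A)=\prod_{i\in A}C_0\rho(r_i)$ otherwise.

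Let $\mathcal C_k$ be the family of sets of dipoles in the plane that, taken alone, form a single cluster at the beginning of level $k$. It contains the molecules of level $k$. We write $\int^\circ$ for an integral with the barycenter fixed, and we set $\Gamma=\lambda^{-0.01}$.

**Lemma 4.2.** *For $k\le J+1$,*

$$
\int^\circ_{\mathcal C_k}\Gamma^{|A|-1}\prod_{i\in A}\rho(r_i)\,(1\vee r_i/\ell_k)^{1/2}\,dA\le CY_k\ell_k^{-2}.
$$

The proof is in Appendix A. In particular, since $C_0^n\le\Gamma^{n-3/2}$ for $n\ge2$,

$$
\int^\circ_{\mathcal C_k,\ |A|\ge2}\rho(A)\,dA\le C\Gamma^{-1/2}Y_k\ell_k^{-2}.\tag{4.5}
$$

## 5. The law of the signs

In this section the unsigned configuration is fixed and arbitrary. We set $\epsilon=\lambda^{1/3}$.

### 5.1. Nested domains

We attach an open set $\Omega_m$ to each molecule, by increasing level. Let $m$ have level $j$. Let $O_m$ be the smallest disk centered at $c_m$, of radius in $[\varrho_j,2\varrho_j]$, whose boundary avoids $B(c_{m'},3\varrho_{m'})$ for all $m'$ of lower level with $\ell_{m'}\ge K_j^{-0.55}\ell_j$.

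Such a disk exists. Indeed, these $m'$ satisfy $D'_{m'}\ge\varrho_j$ by (4.1). By Lemma 4.1(1), a bounded number of them per level can meet the annulus. By Lemma 4.1(4), their diameters then add up to at most $C\lambda^{0.05}\varrho_j$.

The maximal sets $\Omega_c$ of lower level that meet $O_m$ are the *children* of $m$, and $\Omega_m$ is their union with $O_m$. By induction, a child not contained in $O_m$ has $\varrho_c\le K_j^{-0.55}\varrho_j$. Hence

$$
\Omega_m\subset B(c_m,3\varrho_m),\qquad|\Omega_m\setminus O_m|\le CK_m^{-0.55}\varrho_m^2.\tag{5.1}
$$

By Lemma 4.1(1), two of these sets are either disjoint or nested, and those of the same level are disjoint. The diameter of a child is much smaller than its distance to the points of $m$. If $m$ is exposed, then $\Omega_m$ is maximal.

Let $p_m=\sqrt{2\pi\beta}\sum_{i\in m}(x_i-y_i)$, so that $|p_m|\le C\ell_m$. With a large constant $C$, set

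$$
\kappa_m=C\big(K_m^{-0.675}+\epsilon K_m^{-0.36}\big),\qquad Q_m(v)=\big(|p_m\cdot[v]_{O_m}|+\kappa_m\|v\|_{\Omega_m}\big)^2 .
$$

For a disk $B$, Lemma 4.1(1) and (4.1) give $\sum_{O_m\subset B}\ell_m^2\le C\lambda^{0.8}|B|$. By (4.1), the sum of $\kappa_m^2$ over the levels is at most $C\lambda^{0.35}$. Therefore (T2) gives

$$
\sum_mQ_m(v)\le\epsilon\|v\|^2\quad\text{for all }v\in L^2.\tag{5.2}
$$

### 5.2. Gaussian integration

For an open set $\Omega$, let $\mathcal T(\Omega)$ be the space of divergence-free $L^2$ fields on $\mathbb R^2$ that vanish outside $\Omega$. Let $P_\Omega$ be the orthogonal projection on it. We call $v$ *admissible in $\Omega$* if $\operatorname{div}v=0$ in $\Omega$. In that case $(1-P_\Omega)v$ is harmonic in $\Omega$. If $Q$ is the square of a seminorm, set

$$
\mathcal S_\Omega Q(v)=\sup_{\theta\in\mathcal T(\Omega)}\big\{Q((1-P_\Omega)v+\theta)-\|\theta\|^2\big\}.
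$$

If $Q\le\epsilon\|\cdot\|^2$, maximizing over $\|\theta\|$ gives

$$
\mathcal S_\Omega Q(v)\le\frac{Q((1-P_\Omega)v)}{1-\epsilon}.\tag{5.3}
$$

Let $\Omega_c\subset\Omega$ be finitely many disjoint open sets. For each $c$, let $W_c$ be the logarithm of the Laplace transform of a measure carried by finitely many fields in $L^2(\Omega_c)$. Assume that, at every point,

$$
W_c''[v,v]\le\mathcal S_{\Omega_c}Q_c(v)\quad\text{for $v$ admissible in }\Omega_c,
$$

where $Q_c\le\epsilon\|\cdot\|^2_{\Omega_c}$. Write $W=\sum W_c$ and $P=P_\Omega$, and define

$$
\mathcal G(\tau)=\log\mathbb E\,e^{W((1-P)\tau+\theta)},
$$

where $\theta$ is a standard Gaussian field in $\mathcal T(\Omega)$. Only finitely many fields occur in $W$, so we take $\theta$ in the finite-dimensional space spanned by their projections. Let $\pi_\tau$ be the law of $\theta$ reweighted by the integrand.

**Lemma 5.1.** *Let $v$ and $f$ be admissible in every $\Omega_c$.*

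1. *At every point, $\mathcal G''[v,v]\le\mathcal S_\Omega(\sum_cQ_c)(v)$.*
2. *Let $0\le\varpi\le1$ be comparable to a positive constant on each $\Omega_c$, and set $\|v\|_\pm^2=\int|v|^2\varpi^{\mp1}$. Assume that $P$ has norm at most $C$ for $\|\cdot\|_+$. Then $\pi_\tau$ and $\pi_{\tau+v}$ can be coupled so that $\|\theta'-\theta\|_+\le C\epsilon\|(1-P)v\|_+$, and*
$$|\mathcal G''[f,v]|\le C\epsilon\,\|(1-P)f\|_-\,\|(1-P)v\|_+ .$$

*Proof.* Write $\hat v=(1-P)v$. Given $\theta\in\mathcal T(\Omega)$ and $\vartheta_c\in\mathcal T(\Omega_c)$, the field $\theta'=\theta+\sum_c(\vartheta_c-P_{\Omega_c}\theta)$ belongs to $\mathcal T(\Omega)$. It satisfies $\|\theta'\|^2\le\|\theta\|^2+\sum\|\vartheta_c\|^2$, and $\hat v+\theta'=(1-P_{\Omega_c})(\hat v+\theta)+\vartheta_c$ on $\Omega_c$. Hence

$$
W''[\hat v+\theta,\hat v+\theta]-\|\theta\|^2\le S:=\mathcal S_\Omega\Big(\sum_cQ_c\Big)(v).
$$

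The function $(s,\theta)\mapsto\frac12\|\theta\|^2-W((1-P)\tau+s\hat v+\theta)+\frac12Ss^2$ is therefore convex, and (T1) gives (1).

By (5.3) and the Cauchy–Schwarz inequality on each $\Omega_c$, we have $|W''[f,v]|\le C\epsilon\|f\|_-\|v\|_+$. By duality, $P$ is also bounded for $\|\cdot\|_-$. Run the Langevin dynamics of $\pi_\tau$ and $\pi_{\tau+v}$ from the same point with the same noise. Their difference solves

$$
\dot\delta=-\delta+PH(\delta+\hat v),
$$

where $H$ is an average of Hessians of $W$. Testing against $g$ with $\|g\|_-\le1$, and noting that $Pg$ is admissible, we get $\|PH(\delta+\hat v)\|_+\le C\epsilon\|\delta+\hat v\|_+$. Thus $\|\delta\|_+\le C\epsilon\|\hat v\|_+$ at all times, and the coupling follows in the long-time limit. The last bound follows since $\mathcal G'(\tau)[f]$ is the $\pi_\tau$-mean of $W'((1-P)\tau+\theta)[(1-P)f]$. ∎

### 5.3. The convexity estimate

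For a dipole $i$, there is a field $I_i$ with the same divergence as $E_i$, supported within distance $8(r_i\vee1)$ of its midpoint, such that $|I_i|\le C/\operatorname{dist}(\cdot,i)$. One can take the Neumann field of that disk [BS2, Lemma 3.5]. Let $I_m=\sum_{i\in m}I_i$, and define

$$
I_m^\sigma=(1-P_{\Omega_m})\sum_{\Omega_{m'}\subset\Omega_m}\sigma_{m'}I_{m'},\qquad W_m(\tau)=\log\sum_\sigma e^{-\frac12\|I_m^\sigma\|^2+\langle I_m^\sigma,\tau\rangle}.
$$

Let $W_m^\pm$ be defined in the same way with $\sigma_m=\pm1$ fixed, and let $u_m=\frac12(W_m^+-W_m^-)$. The function $u_m$ is odd. Since $W_m^\pm$ are convex,

$$
\operatorname{sech}^2(u_m)\,u_m'[v]^2\le W_m''[v,v]\le\max_\pm(W_m^\pm)''[v,v]+u_m'[v]^2.\tag{5.4}
$$

**Proposition 5.2.** *Let $v$ be admissible in $\Omega_m$. At every point,*

$$
\big|u_m'[v]-p_m\cdot[v]_{O_m}\big|\le\kappa_m\|v\|_{\Omega_m},\tag{5.5}
$$

$$
W_m''[v,v]\le\mathcal S_{\Omega_m}\Big(\sum_{\Omega_{m'}\subset\Omega_m}Q_{m'}\Big)(v).\tag{5.6}
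$$

*Proof.* We argue by induction on the level. We drop the index $m$ from $\Omega,O,K,\ell,\varrho$, and we may assume that $v$ vanishes outside $\Omega$. Write $P=P_\Omega$, $\hat v=(1-P)v$ and $F=(1-P)I_m$.

**Step 1: integrating out the children.** By (5.6) for the children and by (5.2), Lemma 5.1 applies to them. Let $I=\sum_cI_c^\sigma$. The children are disjoint, so $\|I\|^2=\sum_c\|I_c^\sigma\|^2$. Moreover, $I_m^\sigma=(1-P)I+\sigma_mF$ and $e^{\frac12\|PI\|^2}=\mathbb Ee^{\langle I,\theta\rangle}$. Expanding the square gives

$$
W_m^\pm(\tau)=\mathcal G(\tau\mp F)\pm\langle F,\tau\rangle-\tfrac12\|F\|^2,
$$

and hence

$$
u_m'(\tau)[v]=\langle I_m,\hat v\rangle-\tfrac12\int_{-1}^1\mathcal G''(\tau-sF)[F,v]\,ds.\tag{5.7}
$$

**Step 2: the response of the cloud.** Fix $i\in m$, and let $\varpi=\min(1,\operatorname{dist}(\cdot,i)/\varrho)^{2\alpha}$. This weight is comparable to a constant on each child. Its inverse is comparable to $1+\varrho^{2\alpha}|\cdot-x_i|^{-2\alpha}+\varrho^{2\alpha}|\cdot-y_i|^{-2\alpha}$, so it is an $A_2$ weight with a universal constant.

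By interior estimates, a field $g$ that is harmonic in $O$ satisfies $\|g\|_+\le C\|g\|$. This applies to $\hat v$, and also to $(P_{\mathbb R^2}-P)g$ for any $g\in L^2$. Since $P_{\mathbb R^2}$ is bounded for $\|\cdot\|_+$ by (T3), so is $P$. Finally, $\|I_i\|_-\le C((r_i+2)/\varrho)^\alpha$, and $I_i$ is admissible in each child. We apply Lemma 5.1(2) with $f=I_i$ and sum over $i$ with (4.2). This gives

$$
|\mathcal G''[F,v]|\le C\epsilon(\ell/\varrho)^\alpha\|v\|=C\epsilon K^{-0.36}\|v\|.
$$

**Step 3: the direct term.** In $O$ we have $\hat v=\nabla\varphi$ with $\varphi$ harmonic. By the mean value property and a Taylor expansion,

$$
\langle I_m,\hat v\rangle=\sqrt{2\pi\beta}\sum_{i\in m}(\varphi(x_i)-\varphi(y_i))=p_m\cdot[\hat v]_O+O(K^{-0.8}\|v\|).
$$

The field $Pv$ is divergence-free with compact support, so its integral vanishes. Its integral over $O$ is therefore minus its integral over $\Omega\setminus O$, and (5.1) gives $|p_m\cdot[Pv]_O|\le CK^{-0.675}\|v\|$. With (5.7) and Step 2, this proves (5.5).

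**Step 4: summing over the sign.** The function $u_m$ is invariant under translations by $\mathcal T(\Omega)$. Thus (5.5) gives $u_m'[v]^2\le Q_m(\hat v+\theta)$ for every $\theta\in\mathcal T(\Omega)$. We conclude by (5.4) and Lemma 5.1(1). ∎

Let $B_m=B(c_m,30\varrho_m)$. With a large constant $C$, set

$$
q_m(v)=(1+\lambda^{0.1})\,(p_m\cdot[v]_{B_m})^2+C\lambda^{0.9}\varrho_m^2\,[|v|]_{B_m}^2 .
$$

Unlike $Q_m$, this does not depend on the other molecules. By Lemma 4.1(5) and (T2),

$$
q_m(v)\le C\lambda^{0.8}\varrho_m^2[|v|]^2_{B_m},\qquad\sum_{m\text{ exposed}}q_m(v)\le C\lambda^{0.8}\|v\|^2.\tag{5.8}
$$

**Corollary 5.3.** *Let $v\in L^2$ be a gradient that is harmonic in every $B(c_m,3\varrho_m)$. Under the law of the signs,*

$$
\log\mathbb Ee^{\langle E_\omega,v\rangle}\le\frac1{2(1-\epsilon)}\sum_mQ_m(v).
$$

*If $m$ is exposed and $v$ is harmonic in $B_m$, then $\frac1{1-\epsilon}\sum_{m':\,m'^*=m}Q_{m'}(v)\le q_m(v)$.*

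*Proof.* Apply Lemma 5.1(1) to $\Omega=\mathbb R^2$ and the maximal sets $\Omega_m$. Since $(1-P_{\mathbb R^2})I_i=E_i$, the left-hand side equals $\mathcal G(v)-\mathcal G(0)$. The function $\mathcal G$ is even, so the first claim follows from (5.3).

For the second claim, $[v]_{O_m}=[v]_{B_m}$, and $|v|\le C[|v|]_{B_m}$ on $B(c_m,15\varrho_m)$. The term $m'=m$ is handled by Young's inequality and $\kappa_m^2\le C\lambda^{1.35}$. The other terms are at most $C(\lambda K_{m'})^{0.1}\ell_{m'}^2[|v|]_{B_m}^2$, and we sum them with Lemma 4.1(4)–(5). ∎

## 6. Upper bound

We work in the setting of Subsection 4.3. Let $j_0$ be the first level with $\ell_{j_0}\ge\lambda^{-0.005}$. We write $\int f\rho$ for the integral of $f(m)\rho(m)$ over all possible molecules $m$ in $\Lambda$.

### 6.1. The weight of a set of dipoles

Let $A$ be stable and nonempty. Set $f_A(m)=\frac12(1+\lambda^{0.1})q_m(v_A)$ if $m$ has level at most $J$ and $\operatorname{dist}(m,A)>D_m$. Set $f_A(m)=0$ otherwise. Write $\Delta_A=\frac14\|E_A-v_A\|^2$. By (5.8) and Lemma 3.2(1),

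$$
f_A(m)\le\tfrac12\varrho_m^2/\operatorname{dist}(m,A)^2.\tag{6.1}
$$

Consider a family of exposed molecules of level at most $J$, each at distance larger than $D_m$ from $A$. By Young's inequality and (5.8), it satisfies

$$
\tfrac12\sum q_m(E_A)\le\sum f_A(m)+\Delta_A.\tag{6.2}
$$

**Lemma 6.1.** *If $C_0$ is large enough, then, for any factor of the form $1+o(1)$,*

$$
((1+o(1))\zeta)^{|A|}\,w(A)\exp\Big(\Delta_A+\int f_A\rho\Big)\le\rho(A)\,e^{-\Delta_A}.
$$

*Proof.* In $q_m$, we bound the square of a mean by the mean of the square, and we integrate over $c_m$ first. If $f_A(m)\ne0$ and $z\in B_m$, then $\operatorname{dist}(z,A)\ge\ell_m$. For a single dipole of length $r$, the mean of $(p_m\cdot v)^2$ over directions is $\pi\beta r^2|v|^2$. Moreover,

$$
\int_0^{s\wedge\ell_J}r^2\rho(r)\,2\pi r\,dr\le\lambda\bar{\mathsf m}(\lambda\log^+s)+C\lambda^2 .
$$

By (4.1), (4.4) and (4.5), the remaining terms of $f_A$ contribute to the coefficient of $|v_A|^2$ at most

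$$
C\sum_{j\le J}\big(\Gamma^{-1/2}+\lambda^{0.9}K_j^{0.8}\big)Y_j=o(\lambda).
$$

Therefore, by Lemma 3.2(2),

$$
\begin{aligned}
\int f_A\rho&\le\frac{\pi\beta}2\int\big(\lambda\bar{\mathsf m}(\lambda\log^+\operatorname{dist}(z,A))+o(\lambda)\big)|v_A(z)|^2dz\\
&\le\sum_{i\in A}\int_0^{\lambda\log^+r_i}\big(\pi\beta_0^2\bar{\mathsf m}+o(1)\big)\,dt+C\lambda|A| .
\end{aligned}
$$

Also $r^{-\beta}\le r^{-4-(b-o(1))\lambda}$ for $r\ge1$. If $A$ is a single dipole with $r\ge2$, then $w(A)=r^{-\beta}$ and $\Delta_A=0$. The claim follows from (4.3), where $\eta$ absorbs the errors. In the other cases we use Lemma 3.2(3), and $C_0$ absorbs a constant per dipole. ∎

### 6.2. Intensity of the exposed molecules

We bound the intensity by induction on the level. The induction produces tilted measures, which we now define.

**Definition 6.2.** An *environment of height $j$* consists of a finite set $X\subset\Lambda$ and a function $\phi$ from molecules to $\{-\infty\}\cup[0,\infty)$, invariant under reversal, with the following properties.

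- If $m$ has level at most $j$, then $\phi(m)=-\infty$ when $\operatorname{dist}(m,X)\le D_m$. Otherwise $\phi(m)\le\lambda^{0.1}+\varrho_m^2/\operatorname{dist}(m,X)^2$.
- If $m$ has level at most $j_0$ and $\operatorname{dist}(m,X)>D_m$, then $\phi(m)\ge0$.

For $2n+|X|\le2N$, we define $Z_n^\phi$ and $\mathbb P_n^\phi$ by multiplying $w(\omega)$ by $\exp\big(\sum_{m\text{ exposed}}\phi(m)\big)$, and by excluding the configurations that contain a molecule with $\phi=-\infty$. This does not change the law of the signs.

**Lemma 6.3.** *In every environment, $Z^\phi_{n-1}\le(1+o(1))\,\zeta\,Z_n^\phi$.*

*Proof.* Add to $\omega$ a dipole with $r+2\le\ell_{j_0}$, whose midpoint is at distance at least $\lambda^{-0.99}$ from $\omega\cup X\cup\partial\Lambda$. These midpoints fill an area $(1-o(1))V$. Since $D'_{j_0}\le C\lambda^{-0.985}$, the new dipole is a molecule by itself, and it neither changes nor covers the other molecules. By (3.1), averaging over its two orientations multiplies $w(\omega)$ by at least $e^{\beta\mathsf g_1(r)}$. Thus (3.2) gives $nZ_n^\phi\ge(1-o(1))V\mathcal Z_\beta Z^\phi_{n-1}$. ∎

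**Proposition 6.4.** *In every environment of height $j\le J$, the intensity under $\mathbb P_n^\phi$ of the exposed molecules of level at most $j$ is bounded by $\rho$.*

*Proof.* We argue by induction on $j$. It suffices to consider a molecule $A$ of level $j$ with $\phi(A)\ne-\infty$. Then $\phi(A)\le2\lambda^{0.1}$.

**Step 1: removing $A$.** Let $\mathcal E$ be the event that $A$ is an exposed molecule of $\omega\cup A$. It does not depend on the signs in $\omega$. Removing $A$ can only increase the set of the other molecules that are exposed. By (3.1), (3.2) and Lemma 6.3, the intensity at $A$ is at most

$$
((1+o(1))\zeta)^{|A|}\,w(A)\ \mathbb E^\phi_{n-|A|}\big[\mathbf 1_{\mathcal E}\,e^{-\langle E_\omega,E_A\rangle}\big].\tag{6.3}
$$

**Step 2: averaging over the signs.** On $\mathcal E$, the field $E_A$ is harmonic in every $B(c_m,3\varrho_m)$, so Corollary 5.3 applies.

If $|c_m-c_A|>3\ell_j$, then $\Omega_m$ avoids $B(c_A,2\ell_j)$. This follows from Lemma 4.1(1) if the level of $m$ is at most $j$, and from the fact that $A$ is exposed otherwise. Outside that disk, $|E_A(z)|\le C\ell_j|z-c_A|^{-2}$. By (5.2), these molecules contribute at most $C\epsilon$.

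Now let $|c_m-c_A|\le3\ell_j$. Then $m$ has level less than $j$. Follow its chain of covers. As long as a member $m'$ has level less than $j$, Lemma 4.1(1) and (5) give $D_{m'}\le5\ell_j$ and $|c_{m'}-c_A|\le4\ell_j$. The next member cannot have a level higher than $j$, since it would cover $A$. It cannot have level $j$, by Lemma 4.1(1). Hence $m^*$ has level less than $j$ and $|c_{m^*}-c_A|\le4\ell_j$.

Let $f$ be the restriction of $f_A$ to molecules with these two properties. By Corollary 5.3 and (6.2), the expectation in (6.3) is at most

$$
e^{C\epsilon+\Delta_A}\ \mathbb E^\phi_{n-|A|}\big[\mathbf 1_{\mathcal E}\,e^{\sum_{m\text{ exposed}}f(m)}\big].
$$

**Step 3: using the induction hypothesis.** For $s\in[0,1]$, let $\phi_s=\phi+sf$, except that $\phi_s(m)=-\infty$ if $m$ has level less than $j$ and $\operatorname{dist}(m,A)\le D_m$. If $f(m)\neq0$, then $\operatorname{dist}(m,X)\ge2\operatorname{dist}(m,A)$, because $\operatorname{dist}(A,X)>D_j$. By (6.1), $(X\cup A,\phi_s)$ is therefore an environment of height $j-1$. The last expectation is at most

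$$
\frac{Z^{\phi_1}_{n-|A|}}{Z^{\phi_0}_{n-|A|}}=\exp\Big(\int_0^1\mathbb E^{\phi_s}_{n-|A|}\sum_{m\text{ exposed}}f(m)\,ds\Big)\le\exp\Big(\int f_A\rho\Big).
$$

For $j=1$ we simply have $f=0$. Lemma 6.1 concludes the proof. ∎

### 6.3. Control of the large molecules

Let $U_k$ be the union of the molecules of level larger than $k$. Let $L_k$ be the number of its dipoles that belong, at the beginning of level $k+1$, to a cluster of at least two dipoles. Set $\bar n_k=VY_k\ell_k^{-2}$.

**Proposition 6.5.** *For $n\le N$ and every integer $k$ with $j_0\le k\le J$,*

$$
\mathbb E_n|U_k|\le C\bar n_k,\qquad\mathbb E_nL_k=o(\bar n_k),\qquad\mathbb E_n\|E_{U_k}\|^2\le Ck\bar n_k.\tag{6.4}
$$

*Let $0\le f\le\lambda^{0.1}$ be a function on molecules, invariant under reversal. Let $F$ be its sum over the exposed molecules of $\omega\setminus U_k$. Then*

$$
\mathbb E_nF\le\int f\rho+C\bar n_k.\tag{6.5}
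$$

*Proof.* Fix the value $U$ of $U_k$. The other molecules have level at most $k$ and lie at distance larger than $D_m$ from $U$. Let $\phi_s=s(f+f_U)$ on such molecules, and $\phi_s=-\infty$ on all others, with the convention $f_\emptyset=0$. By (6.1), $(U,\phi_s)$ is an environment of height $k$.

By Corollary 5.3 and (6.2), the density of $U$ weighted by $e^F$ is at most $w(U)e^{\Delta_U}Z^{\phi_1}_{n-|U|}/Z_n$. We interpolate in $s$ with Proposition 6.4, and then apply Lemma 6.3 with $\phi=0$. This gives

$$
Z^{\phi_1}_{n-|U|}\le e^{\int(f+f_U)\rho}\,Z_{n-|U|}\le e^{\int(f+f_U)\rho}\,((1+o(1))\zeta)^{|U|}Z_n .
$$

By Lemma 6.1, the weighted density is at most $e^{\int f\rho}\rho(U)e^{-\Delta_U}$.

The set $U$ is a disjoint union of elements of $\mathcal C_{k+1}$. An integral over such unions of a product of weights is at most the exponential of the integral of one weight. Since $(eC_0)^p\Gamma^{p/4}\le\Gamma^{p-1}$ for $p\ge2$, Lemma 4.2 gives

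$$
\mathbb E_n\exp\Big(F+|U_k|+\tfrac14L_k\log\Gamma+\tfrac12\sum_{i\in U_k}\log^+\frac{r_i}{\ell_{k+1}}+\Delta_{U_k}\Big)\le\exp\Big(\int f\rho+C\bar n_k\Big).
$$

We conclude by Jensen's inequality. For the last bound in (6.4), we also use Lemma 3.2(2) with the constant function. ∎

### 6.4. The bound phase

Take $T=\infty$, and let $\bar{\mathsf x}_\infty>0$ be the limit of the decreasing function $\bar{\mathsf x}$. A dipole longer than $\ell_k$ belongs to $U_k$, and $Y_k\le C\lambda^2\ell_k^{-\lambda\bar{\mathsf x}_\infty}$. Thus (6.4) gives

$$
\nu_N(r>R)\le CR^{-2-\lambda\bar{\mathsf x}_\infty}\quad\text{for all $N$ and }R\ge\ell_{j_0}.\tag{6.6}
$$

If $\beta_0=4$ and $b>b_*$, the choice $T=\infty$ is allowed for small $\eta$, and $\bar{\mathsf x}_\infty\to\sqrt{b^2-b_*^2}$ as $\eta\to0$. This proves the upper bound in Theorem 1(3).

If $\beta_0>4$, the choice $T=\infty$ is allowed by taking $b$ large. Every sequence with $\lambda\to0$ and $4+(b_*+\eta)\lambda\le\beta\le B$ has a subsequence of one of these two kinds. This proves that the dipoles are bound in the range stated in Theorem 1(2).

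## 7. Lower bound

In this section $\beta=4+(b+o(1))\lambda$, except where Proposition 7.3 says otherwise. We fix $0<t_1<T<T_b$, and we take $\eta$ so small that Subsection 4.3 applies. Then $K_j\le C/\lambda$ for $j\le J$. Set $R_1=e^{t_1/\lambda}$, $U=U_J$ and

$$
\mathsf M_n(R)=\frac1V\,\mathbb E_n\sum_ir_i^2\,\mathbf 1_{r_i\le R}.
$$

In particular, $\mathsf M_N(R)=\lambda^2\int_{r\le R}r^2d\nu_N$.

### 7.1. Active dipoles

We condition on $U$ and on the unsigned molecules of $\omega\setminus U$, and we apply Section 5 to these molecules. We couple their signs with a divergence-free field $\theta$ through the weight

$$
e^{-\frac12\|\theta\|^2}\prod_{m:\ \Omega_m\text{ maximal}}\exp\Big(-\tfrac12\|I_m^\sigma\|^2+\langle I_m^\sigma,\theta-E_U\rangle\Big).\tag{7.1}
$$

Integrating over $\theta$ gives back the conditional law of the signs. The law of $\theta$ is $\pi_{-E_U}$, in the notation of Subsection 5.2. Given $\theta$, the factors in (7.1) are independent. We write $u_m$ for $u_m(\theta-E_U)$.

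A dipole is *active* if it has length at most $R_1$ and is, by itself, an exposed molecule of $\omega\setminus U$.

**Lemma 7.1.** *For $n\le N$, we have $\mathbb E_n\sum_i(r_i\wedge R_1+2)^2\le C\lambda V$, and*

$$
\mathbb E_n\sum_{i\text{ not active}}r_i^2\,\mathbf 1_{r_i\le R_1}+\mathbb E_n\sum_{m\text{ active}}r_m^2\tanh^2u_m=o(\lambda V).
$$

*Proof.* By (6.4), the expectation of $\sum_m|m|\ell_m^2$ over molecules of level at most $J$ is at most

$$
N\ell_{j_0}^2+CV\sum_{k\le J}Y_k\le C\lambda V.
$$

The dipoles of $U$ contribute at most $CR_1^2\bar n_J$, which is exponentially small compared with $\lambda V$. This gives the first bound.

Consider the other dipoles that are not active. Those in molecules of level at most $j_0$ contribute $N\ell_{j_0}^2=o(\lambda V)$. Those in higher molecules of at least two dipoles contribute $o(\lambda V)$, by the bound on $L_k$. By Lemma 4.1(4), the dipoles in molecules covered by a given $m'$ contribute at most $C\lambda^{0.1}\ell_{m'}^2$. Their total is again $o(\lambda V)$.

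It remains to treat $u_m$. By (5.2) and (5.5), $u_m$ is $\sqrt\epsilon$-Lipschitz for $\|\cdot\|_{\Omega_m}$ in admissible directions. By (T1), the conditional variance of $\tanh u_m$ is at most $2\epsilon$.

Under $\pi_0$, the mean of $\tanh u_m(\theta)$ vanishes by symmetry. We couple $\pi_0$ with $\pi_{-E_U}$ by Lemma 5.1(2), with $\varpi=1$. The two arguments of $u_m$ then differ by an admissible field of norm at most $C\|E_U\|$. The sets $\Omega_m$ of the active dipoles are disjoint, so the squares of the conditional means of $\tanh u_m$ add up to at most $C\|E_U\|^2$. The second sum in the statement therefore has expectation at most $C\epsilon\lambda V+CR_1^2J\bar n_J=o(\lambda V)$. ∎

### 7.2. Polarization by an inserted dipole

Let $r\ge2$. Let $A=(x,y)$ be a random dipole independent of $\omega$, with $r\le|x-y|\le2r$. We assume that, given $x-y$, its position is uniform among those that fit in $\Lambda$.

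**Lemma 7.2.** *There are a number $\delta=o(\lambda)$, independent of $r,n,N$, and a random variable $G$ with $0\le G\le C\lambda^{0.96}\log r$, such that*

$$
\mathbb E_nG\ge\int_1^r\big(\pi\beta^2\mathsf M_n(s\wedge R_1)-\delta\big)\frac{ds}s-C\lambda\log\frac1\lambda-o_N(1).\tag{7.2}
$$

*Moreover, let $0<\vartheta\le1$, and let $\mathcal E$ be an event that depends only on $A$, on the unsigned configuration and on independent randomness. Then*

$$
\mathbb E_n\big[\mathbf 1_{\mathcal E}\,e^{-\vartheta\langle E_\omega,E_A\rangle}\big]\ge\mathbb P_n(\mathcal E)\exp\big(\vartheta^2\,\mathbb E_n[\mathbf 1_{\mathcal E}G]\big).\tag{7.3}
$$

*Proof.* Let $\tau=\theta-E_U$ and $v=-\vartheta E_A$. Given $\theta$, the logarithm of the conditional mean of $e^{\langle E_\omega,v\rangle}$ is

$$
\langle E_U,v\rangle+\sum_{\Omega_m\text{ maximal}}\big(W_m(\tau+v)-W_m(\tau)\big).
$$

Its linear part is the conditional mean of $\langle E_\omega,v\rangle$, and each remainder is nonnegative by convexity.

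We keep the remainders of the active $m$ for which $d_m=\operatorname{dist}(c_m,A)$ lies in $[D_m',\lambda r]$. For these, (5.5) gives $u_m'[v]=p_m\cdot v(c_m)+\vartheta\,o(\ell_m/d_m)$ at every point. In particular, $u_m$ varies by $o(1)$ between $\tau$ and $\tau+v$. At $c_m$, the field of the farther charge of $A$ is $O(\lambda/d_m)$. Let $\psi_m$ be the angle between $p_m$ and the direction of the nearer charge. By (5.4), the sum of the remainders is at least $\vartheta^2G$, where

$$
G=\frac12\sum_m\operatorname{sech}^2(u_m)\,\frac{\big(\beta^2r_m^2\cos^2\psi_m-o(1)\ell_m^2\big)_+}{d_m^2}.
$$

The mean of $\mathbf 1_{\mathcal E}\langle E_\omega,v\rangle$ vanishes by the global reversal of all charges. Jensen's inequality given $\mathcal E$ therefore yields (7.3).

By Lemma 4.1(1), each level $j$ and each dyadic range of $d_m$ contribute at most $CK_j^{-1.96}$ to $G$. This gives the upper bound on $G$.

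Finally, we integrate over the position of $A$. By the separation of the molecules, those within $3r$ of $\partial\Lambda$ contribute $o_N(1)$. Each other active molecule contributes at least

$$
V^{-1}\operatorname{sech}^2(u_m)\big(\pi\beta^2r_m^2-o(1)\ell_m^2\big)\log^+(\lambda r/D_m').
$$

We have

$$
\log^+(\lambda r/D_m')\ge\int_1^r\mathbf 1_{r_m\le s}\frac{ds}s-C\log\frac1\lambda ,
$$

and the left-hand side is at most $\log r$. Lemma 7.1 now gives (7.2). ∎

### 7.3. Proof of the convergence to the flow

*Proof of Theorem 2.* We prove the statement at time $t_1$, for $\beta=4+(b+o(1))\lambda$.

**Step 1: upper bound.** Apply (6.5) with $k=J$. We take $f=\lambda^{0.1}(r/R_1)^2$ on single dipoles of length $r\le R_1$, and $f=0$ on other molecules. With Lemma 7.1, this gives

$$
\mathsf M_N(R_1)\le\lambda\bar{\mathsf m}(t_1)+C\lambda^{-0.1}R_1^2Y_J\ell_J^{-2}+o(\lambda)=\lambda\bar{\mathsf m}(t_1)+o(\lambda).
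$$

As $\eta\to0$, we have $\bar{\mathsf m}(t_1)\to\mathsf m(t_1)$.

**Step 2: the activity.** Let $n=N-k$, with $k$ fixed and $N$ large. We claim that

$$
Z_{n-1}/Z_n\ge(1-o(1))\zeta.\tag{7.4}
$$

By (6.4), the expected number of dipoles of length at most $\ell_{j_0}$ is $(1-o(1))N$. By (3.2), it is at most

$$
\frac{Z_{n-1}}{Z_n}\int_{r\le\ell_{j_0}}w(A)\,\mathbb E_{n-1}e^{-\langle E_\omega,E_A\rangle}\,dA .
$$

With a smooth cutoff of the potential at distance $\lambda^{-1/2}$ from $A$, we write $E_A$ as the sum of two gradients. The far one has norm $O(\lambda^{1/2}\ell_{j_0})=o(1)$. The near one is orthogonal to $E_\omega$ unless $\omega$ has a point within $3\lambda^{-1/2}$ of $A$. On average over the position of $A$, this event has probability $O(\lambda)$. By Lemma 3.1 and the Cauchy–Schwarz inequality, the average of the expectation is at most

$$
e^{o(1)}+C\lambda^{1/2}e^{\|E_A\|^2}\le e^{o(1)}+C\lambda^{1/2}\ell_{j_0}^{2\beta}=1+o(1).
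$$

This proves (7.4).

**Step 3: lower bound.** Let $A$ have a given length $r\in[2,R_1]$. Let $\mathcal E$ be the event that $\operatorname{dist}(i,A)>r_i\wedge r$ for all $i\in\omega$. On $\mathcal E$, the configuration $\omega\cup A$ is stable. By Lemma 7.1, $\mathbb P_{n-1}(\mathcal E^c)\le C\lambda$, so that $\mathbb E_{n-1}[\mathbf 1_{\mathcal E^c}G]\le C\lambda^{0.96}$. Combining (3.2), (7.4) and Lemma 7.2, we obtain for $R\le R_1$

$$
\mathsf M_n(R)\ge(1-o(1))\,\zeta\int_2^R2\pi r^{3-\beta}\exp\Big(\pi\beta^2\int_1^r\mathsf M_{n-1}(s)\frac{ds}s\Big)dr-o_N(1).
$$

Let $\mathsf m_k(t)=\liminf_{\lambda\to0}\liminf_{N\to\infty}\lambda^{-1}\mathsf M_{N-k}(e^{t/\lambda})$. By Fatou's lemma, for $t\le t_1$,

$$
\mathsf m_k(t)\ge\frac{2\pi}{\mathcal Z_4}\int_0^t\exp\Big(-bs+16\pi\int_0^s\mathsf m_{k+1}\Big)ds .
$$

The right-hand side is increasing in $\mathsf m_{k+1}$, so $\mathsf m_0$ dominates every Picard iterate started from $0$. These iterates increase to the solution of the corresponding integral equation, which is $\mathsf m$. ∎

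### 7.4. Proof of the unbinding

We now pass to lengths beyond any fixed scale, at fixed $\lambda$.

**Proposition 7.3.** *Fix $\beta>0$ and $\lambda\in(0,1)$, and let $\nu$ be a limit law with $\int r^2d\nu<\infty$. Let $\mu=0$. In the setting of Subsections 7.1 and 7.2, we also allow any*

$$
\mu<\mu_1:=\pi\beta^2\liminf_{N\to\infty}\mathsf M_N(R_1)-\delta .
$$

*Then there is $c>0$ such that $\nu([R,2R])\ge cR^{2-\beta+\mu}$ for all large $R$.*

*Proof.* We may assume that $\mu\ge0$. Constants may now depend on everything except $R$ and $N$. We let $N\to\infty$ along the subsequence that defines $\nu$.

**Step 1: adding short dipoles.** Let $H_n$ be the integral, over stable configurations of $n$ dipoles, of $w(\omega)$ times the number of dipoles with length in $[R,2R]$. Add a dipole of length at most $1/100$, with midpoint at distance at least $1/10$ from $\omega\cup\partial\Lambda$, and average over its two orientations. As in Lemma 6.3, this gives

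$$
Z_{n-1}\le CZ_n,\qquad H_{n-1}\le CH_n\qquad\text{for }n\le N.\tag{7.5}
$$

**Step 2: a local modification.** Let $A$ be uniform among the dipoles in $\Lambda$ with length in $[R,2R]$, and let $i_0$ be uniform in $\omega$. For a parameter $L$, let $\xi$ consist of $i_0$ and of the dipoles $i$ with $r_i\le L$ and $\operatorname{dist}(i,A)\le L$. For an integer $n_1$, let $\mathcal E$ be the event that

- $r_{i_0}\le L$ and $|\xi|\le n_1+1$;
- $\operatorname{dist}(i,A)>r_i\wedge2R$ for every $i$ with $r_i>L$.

Uniformly in $R$,

$$
\limsup_N\mathbb P_N(\mathcal E^c)\le\nu(r\ge L)+C\int_{r\ge L}r^2d\nu+CL^2/n_1,
$$

where $C$ does not depend on $L$ or $n_1$. Given $\varepsilon\in(0,\frac12)$, we fix $L$ and then $n_1$ so that the right-hand side is less than $\varepsilon$.

On $\mathcal E$, the configuration $\omega'=(\omega\setminus\xi)\cup A$ is stable. We apply (3.2) to $\xi$ and integrate over $\xi$. The integral over $i_0$ is $O(V)$, which is compensated by the probability $1/N$ of choosing it. The integral over each other element of $\xi$ is $O(1)$. By (7.5),

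$$
Z_NVR^2\ \mathbb E_N\Big[\mathbf 1_{\mathcal E}\frac{w(\omega')}{w(\omega)}\Big]\le C\sum_{k=0}^{n_1}H_{N-k}\le CH_N=CZ_NN\,\nu_N([R,2R]).\tag{7.6}
$$

**Step 3: the change of weight.** On $\mathcal E$, both $\|E_\xi\|$ and $\langle E_A,E_\xi\rangle$ are bounded, since $\mathsf g_1$ is Lipschitz. Hence

$$
w(\omega')/w(\omega)\ge cR^{-\beta}\exp\big(-\langle E_\omega,E_A\rangle+\langle E_\omega,E_\xi\rangle\big).
$$

For every $s>0$, consider the intensity of the dipoles $i$ of length at most $L$, weighted by $e^{s|\langle E_\omega,E_i\rangle|}$. It is bounded, by (3.2), (7.5) and Lemma 3.1. Since $|\xi|\le n_1+1$ on $\mathcal E$, it follows that $\mathbb E_N[\mathbf 1_{\mathcal E}e^{s|\langle E_\omega,E_\xi\rangle|}]\le C_s$ for every $s$. By Hölder's inequality, for $0<\vartheta<1$,

$$
\mathbb E_N\Big[\mathbf 1_{\mathcal E}\frac{w(\omega')}{w(\omega)}\Big]\ge c_\vartheta R^{-\beta}\ \mathbb E_N\big[\mathbf 1_{\mathcal E}e^{-\vartheta\langle E_\omega,E_A\rangle}\big]^{1/\vartheta}.
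$$

The last expectation is at least $\mathbb P_N(\mathcal E)\ge\frac12$, by the global reversal of charges. This settles the case $\mu=0$.

If $0<\mu<\mu_1$, Lemma 7.2 shows that the last factor is at least $cR^{\vartheta(\mu_1-C\varepsilon)}$ for large $N$, where $C$ does not depend on $\varepsilon$. We choose $\varepsilon$ small and $\vartheta$ close to $1$, so that this exponent is at least $\mu$. In both cases we conclude by (7.6), since $[R,2R]$ is closed. ∎

*End of the proof of Theorem 1.* If $\beta\le4$ and $\nu$ has a finite second moment, Proposition 7.3 gives $\nu([R,2R])\ge cR^{-2}$ for all large $R$. This is a contradiction, which proves (1).

Now let $\beta=4+(b+o(1))\lambda$. By the proof of Theorem 2, $\mu_1\ge\lambda(16\pi\mathsf m(t_1)-o(1))$. Every limit law with a finite second moment therefore satisfies

$$
\nu([R,2R])\ge cR^{-2-\lambda(\mathsf x(t_1)+o(1))}\quad\text{for all large }R.\tag{7.7}
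$$

If $b<b_*$, we choose $t_1<T_b$ with $\mathsf x(t_1)<0$. For small $\lambda$, the bound (7.7) is then incompatible with a finite second moment. Every sequence with $\lambda\to0$ and $4\le\beta\le4+(b_*-\eta)\lambda$ has a subsequence of this form. Together with (1) and Subsection 6.4, this proves (2).

If $b>b_*$, the second moment is finite by (6.6). We choose $t_1$ so large that $\mathsf x(t_1)\le\sqrt{b^2-b_*^2}+\eta/2$. Then (7.7) gives the lower bound in (3). ∎

## Appendix A. Auxiliary estimates

*Proof of Lemma 4.2.* The argument is a level-by-level version of the tree estimate of Kotecký and Preiss [KP]. Let $a_j=\Gamma\sum_{i\ge j}K_i^{-1.09}$, which is at most $1$ by (4.1). Let

$$
d\mu_k(A)=\prod_{i\in A}\Gamma\rho(r_i)(1\vee r_i/\ell_k)^{1/2}\,dA .
$$

Note that $\mu_k\le\mu_j$ for $j\le k$. We prove by induction on $k\le J+1$ that

$$
\int^\circ_{\mathcal C_k}e^{a_k|A|}\big(1+s(A)/\ell_k\big)\,d\mu_k\le C_1\Gamma Y_k\ell_k^{-2}.\tag{A.1}
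$$

Fix $k$, and assume (A.1) at all lower levels. Set

$$
\psi(s)=\min\big((s/\ell_k)^{2.2},\ s/\ell_k\big),\qquad g_j(A)=e^{a_j|A|-\ell_j/s(A)}\,\psi(s(A)),\qquad\Phi_j=\int^\circ_{\mathcal C_j}g_j\,d\mu_k .
$$

Since $\ell_j/s(A)\le2$ on $\mathcal C_j$, the left-hand side of (A.1) is at most $C\Phi_k$. The elements of $\mathcal C_1$ are single dipoles, and a direct integration gives $\Phi_1\le C\Gamma Y_k\ell_k^{-2}$. We show that, for $j<k$,

$$
\Phi_{j+1}\le\Phi_j+\Gamma Y_j\ell_j^{-2}(\ell_j/\ell_k)^{2.2}.\tag{A.2}
$$

Summing over $j$ with (4.4) then proves (A.1), with $C_1$ independent of $k$. Below, constants may depend on $C_1$, and they are absorbed by taking $\lambda$ small. We drop the index $j$ from $K,\ell,D,D'$.

**Step 1: links of the first type.** Consider $A=A_0\cup\dots\cup A_p$, where $p\ge0$ and the clusters $A_i\in\mathcal C_j$ are connected by links of length at most $D$. This includes the clusters that pass to level $j+1$ unchanged. Let $A_0$ have the largest size, and choose a spanning tree rooted at $A_0$. The definition of the size gives $s(A)\le s(A_0)\,(C(1+D/s(A_0)))^p$.

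Let $\Sigma(B)=(a_j-a_{j+1})|B|+\ell/s(B)$, and let $A_i^-$ be the parent of $A_i$. Since $\psi(s')\le(s'/s)^{2.2}\psi(s)$ for $s'\ge s$,

$$
g_{j+1}(A)\le g_j(A_0)\,e^{-\Sigma(A_0)}\prod_{i=1}^pCe^{a_{j+1}|A_i|}\big(1+D/s(A_i^-)\big)^{2.2}.
$$

A cluster $B$ is covered by $n(B)\le C\min(|B|,1+s(B)/D)$ disks of radius $D$. The translates of $B'$ that come within distance $D$ of $B$ thus have measure at most $CD^2n(B)n(B')$. By (A.1) at level $j$ and (4.4),

$$
C\big(1+D/s(B)\big)^{2.2}\int_{\operatorname{dist}(B',B)\le D}e^{a_{j+1}|B'|+\Sigma(B')}d\mu_k(B')\le C\Gamma K^{-1.1}n(B)\big(1+D/s(B)\big)^{2.2}.
$$

If $s(B)\ge D$, the right-hand side is at most $C\Gamma K^{-1.1}|B|\le(a_j-a_{j+1})|B|$. Otherwise it is at most $C\Gamma K^{-0.11}(\ell/s(B))^{2.2}\le\ell/s(B)$. In both cases it is at most $\Sigma(B)$.

By induction on the depth of the tree, the integral of the product over all trees rooted at $A_0$ is at most $e^{\Sigma(A_0)}$. These clusters therefore contribute at most $\Phi_j$ to $\Phi_{j+1}$.

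**Step 2: links of the second type.** Such a cluster is a union of $p+1$ candidates with $p\ge200$, and its size is at most $(2p+1)^{1/\alpha}D'$. By (A.1) at level $j$, integrating over a candidate within distance $D'$ of a given one costs at most $C\Gamma K^{-0.04}$. By Cayley's formula, these clusters contribute at most

$$
C\Gamma Y_j\ell^{-2}\,\psi(\ell)\,K^{2.2}\sum_{p\ge200}\big(C\Gamma K^{-0.04}\big)^p .
$$

Since $C\Gamma K^{-0.04}\le K^{-0.02}$, this is smaller than the last term of (A.2). ∎
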